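\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\Gi}{\Gamma_\infty}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\gap}{gap}

\begin{document}

\title[Lehmer bounds from one supersingular prime]{Lehmer bounds of optimal exponent in every dimension from one supersingular prime}
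\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety of dimension $g$ over a number field $K$ with at least one prime of good supersingular reduction. We show that $\hh(P)\ge c(\varepsilon)D_{\tors}^{-1/g-\varepsilon}$ for every point $P$ outside the proper algebraic subgroups of $A$, where $D_{\tors}$ is the degree of $P$ over $K(A_{\tors})$. This is David's relative Lehmer conjecture up to $\varepsilon$. For an elliptic curve with such a prime we deduce $\hh(P)\ge c\,[K(P):K]^{-1}\exp(-c'\sqrt{\log a})$, where $a$ is the largest degree of an alternating composition factor of the Galois group of $P$. In particular the elliptic Lehmer conjecture holds, with no loss, for the solvable points of every elliptic curve over $\QQ$.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an abelian variety of dimension $g$ over a number field $K$, and $\hh$ the N\'eron--Tate height of an ample symmetric line bundle $L$. For $P\in A(\Kbar)$ let $g(P)$ be the dimension of the smallest algebraic subgroup containing $P$. David and Hindry \cite{DH} conjectured that every non-torsion $P$ satisfies
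$$\hh(P)\ \ge\ c\,D^{-1/g(P)},\qquad D=[K(P):K].$$
For $g=1$ this is the elliptic Lehmer conjecture. David's relative conjecture (see \cite{Car}) asks for the same inequality with $D$ replaced by
$$D_{\tors}=[K_{\tors}(P):K_{\tors}],\qquad K_{\tors}=K(A_{\tors}).$$
Under complex multiplication both are known up to $\varepsilon$ in the exponent, by work of Laurent \cite{Lau}, David and Hindry \cite{DH} and Carrizosa \cite{Car}. For arbitrary elliptic curves Masser \cite{Mas} obtained the exponent $3+\varepsilon$, and Galateau and Mah\'e \cite{GMa} proved the conjecture when $K(P)/K$ is Galois. Habegger \cite{Hab} settled the case $D_{\tors}=1$ for elliptic curves over $\QQ$. Recently Mello \cite{Mel} showed that on an elliptic curve with a prime of good supersingular reduction every non-torsion point satisfies
\begin{equation}\label{eq:mello}
\hh(P)\ \ge\ \frac cD\exp\bigl(-c'\sqrt{\log 3D}\bigr),
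\end{equation}
and deduced the exponent $1+o(1)$ for abelian varieties isogenous to products of such curves.

Throughout, $A$ has good supersingular reduction at a prime $\p$ of $K$, of residue characteristic $p$. This means that the reduction is geometrically isogenous to a power of a supersingular elliptic curve. We write $\omega(P)$ for the least $m\ge1$ such that a non-zero section of $L^m$ defined over $K_{\tors}$ vanishes at $P$.

Our main result reaches the conjectured exponent in every dimension, for the relative degree, from this one prime.

\begin{mainthm}\label{thm:main}
For every $\varepsilon>0$ there is $c>0$, depending only on $A$, $L$, $K$, $\p$ and $\varepsilon$, such that every non-torsion $P\in A(\Kbar)$ satisfies
\begin{enumerate}[label=\rm(\roman*)]
\item $\hh(P)\ge c\,D_{\tors}^{-1/g(P)-\varepsilon}$;
\item $\hh(P)\ge c\,\omega(P)^{-1-\varepsilon}$, if $g(P)=g$.
\end{enumerate}
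In particular $\hh$ is bounded below by a positive constant on the non-torsion points of $A(K_{\tors})$.
\end{mainthm}

The exponent is optimal, as the division points of a fixed point show. In each dimension the hypothesis holds for a positive proportion of the odd hyperelliptic Jacobians over $\QQ$, almost all of which have endomorphism ring $\ZZ$ (\S\ref{sec:examples}).

Applied to the powers of an elliptic curve, Theorem \ref{thm:main} removes the exponential factor in \eqref{eq:mello} unless the Galois group has a large alternating composition factor. Let $a(P)$ be the largest $m\ge5$ such that $\mathfrak A_m$ is a composition factor of the Galois group of the normal closure of $K(P)/K$, and put $a(P)=1$ if there is none. Put $D_0=\min_{k\ge1}[K(kP):K]$.

\begin{mainthm}\label{thm:ell}
Let $A=E$ be an elliptic curve.
\begin{enumerate}[label=\rm(\roman*)]
\item There are $c,c'>0$ such that every non-torsion $P\in E(\Kbar)$ satisfies
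$$\hh(P)\ \ge\ \frac cD\exp\bigl(-c'\sqrt{\log a(P)}\bigr).$$
\item For every $\eta>0$ there is $c>0$ such that $\hh(P)\ge c/D$ for every non-torsion $P$ with $a(P)\le D_0^{1-\eta}$.
\end{enumerate}
\end{mainthm}

Since $a(P)\le D$, part (i) contains \eqref{eq:mello}, which is used in the last step of its proof.

\begin{corollary}
Let $E$ be an elliptic curve over a number field with a real embedding. Then $\hh(P)\ge c/D$ for all non-torsion points $P$ defined over solvable extensions of this field.
\end{corollary}

\begin{proof}
Elkies \cite{Elk87,Elk89} provides a supersingular prime, and these points have $a(P)=1$.
\end{proof}

We do not prove the elliptic Lehmer conjecture in full. For Galois group $\mathfrak S_D$ or $\mathfrak A_D$, Theorem \ref{thm:ell} gives no more than \eqref{eq:mello}, and we need the supersingular prime.

From \cite{Mel} we take the idea of a congruence whose modulus grows under multiplication by $p$. We prove such a congruence in every dimension (Lemma \ref{lem:witt}) and apply it to an orbit $S$ of $\Gal(\Kbar/K_{\tors})$. If $S$ is defined low in the tower of $p$-power torsion fields, the initial congruence comes from Frobenius. Otherwise it comes from a high ramification group, as in \cite{ADv,AZ,Hab}. To control that group we use a theorem of Sen, as Conti and Terracini \cite{CT} do for the Weil height. In place of a zero estimate we use Hilbert functions and a geometric induction, following Amoroso and Viada \cite{AV09,AV12}.

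With a single prime there is a further obstacle: the ramification group may merely translate $S$ by torsion points, and then the congruence yields nothing. We call the number of layers of the tower on which this happens the \emph{gap} of $S$. Adding all these translates to $S$ closes the gap, but makes $S$ much too large. We therefore pass to a tuple of conjugates in $A^r$. The number of translates needed does not grow with $r$, so for large $r$ they can be absorbed in an abelian subvariety of relatively small dimension, which we project away. A new gap may open, but lower in the tower, and for a suitable tuple the process stops after a bounded number of steps.

Table \ref{tab} compares the bounds, for points with $g(P)=g$ and up to constant factors.

\begin{table}[h!]
\centering\small
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|l|l|}
\hline
Lower bound & Hypothesis & Reference\\
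\hline
$D^{-3-\varepsilon}$ & $g=1$ & Masser \cite{Mas}\\
$D^{-1/g-\varepsilon}$ & complex multiplication & David--Hindry \cite{DH}\\
$D_{\tors}^{-1/g-\varepsilon}$ & complex multiplication & Carrizosa \cite{Car}\\
$D^{-1}$ & $g=1$, $K(P)/K$ Galois & Galateau--Mah\'e \cite{GMa}\\
$D^{-1-o(1)}$ & $g=1$, one supersingular prime & Mello \cite{Mel}\\
\hline
$D_{\tors}^{-1/g-\varepsilon}$ & one supersingular prime & Theorem \ref{thm:main}\\
$D^{-1}$ & $g=1$, one supersingular prime, $a(P)\le D_0^{1-\eta}$ & Theorem \ref{thm:ell}\\
\hline
\end{tabular}
\vspace{4pt}
\caption{Lower bounds for $\hh(P)$.}\label{tab}
\end{table}

Sections \ref{sec:interp}--\ref{sec:descent} contain the geometric and diophantine tools, which do not use supersingularity. Sections \ref{sec:tower} and \ref{sec:cong} contain the analysis at $\p$. Theorem \ref{thm:main} is proved in \S\ref{sec:gap} and Theorem \ref{thm:ell} in \S\ref{sec:groups}, and \S\ref{sec:examples} gives examples.

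\section{Interpolation and packets}\label{sec:interp}

In this section we fix conventions and introduce the finite sets to which the method applies.

\subsection{Conventions}
Enlarging $K$ does not increase $D_{\tors}$ or $\omega(P)$, and changing $L$ alters $\hh$ and $\omega$ by bounded factors. So in proving Theorem \ref{thm:main} we may assume the following.
\begin{itemize}
\item All endomorphisms of $A$, hence all abelian subvarieties of its powers, are defined over $K$, and $A[p^2]\subset A(K)$.
\item $N\p=q^2$, and the Frobenius endomorphism of the reduction is $[q]$.
\item $A$ extends to an abelian scheme $\mathcal A$ over a principal ring $\mathfrak o$, obtained from $\OO_K$ by inverting finitely many primes other than $\p$. A symmetric extension of $L$ embeds $\mathcal A$ in $\mathbb P^N_{\mathfrak o}$, and every section of a power of it is given by a form.
\end{itemize}
Every power $A^r$, with the Segre embedding, satisfies these conditions and has the same field $K_{\tors}$. So what we prove for $A$ also holds for $A^r$. The letters $c,C$ denote positive constants that may change from line to line. They depend on the data above and on the parameters already fixed. Put
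$$\Gamma=\Gal(\Kbar/K),\qquad\Gi=\Gal(\Kbar/K_{\tors}).$$
For a point or subset of $A(\Kbar)$, a bar denotes its image in $A(\Kbar)\otimes\QQ$. We write $\Stab(X)$ for the group of translations preserving $X$.

\subsection{Degrees of definition}
A closed subset of $A_{\Kbar}$ is \emph{cut out in degree $m$} if it is the common zero set of sections of line bundles algebraically equivalent to $L^m$. Every line bundle algebraically equivalent to $L$ is very ample. So such a set is the zero set in $A$ of forms of degree $m+1$, and is cut out in every higher degree. Let $\cl_m(S)$ be the smallest set cut out in degree $m$ that contains $S$; for real $m$ use $\lfloor m\rfloor$. The operation $\cl_m$ commutes with translations and with $\Gamma$. For finite $S$, let $\delta(S)$ be the least $m\ge1$ with $\cl_m(S)=S$.

Let $H(W;\nu)$ be the Hilbert function of a reduced closed set $W\subseteq A$. A finite set $S$ \emph{imposes independent conditions in degree $\nu$} if $H(S;\nu)=|S|$. For $W$ of pure dimension $d$ we use two bounds.
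\begin{enumerate}[label=(H\arabic*)]
\item (Chardin \cite{Cha}) $H(W;\nu)\le\binom{\nu+d}d\deg W$.
\item (Chardin--Philippon \cite[Cor.~3]{CP}; see also \cite[\S2.2]{GM}) Let $W=W_1\cup\dots\cup W_s$, where each $W_i$ is a union of $d$-dimensional irreducible components of a set cut out in degree $m$. Then for some $m'\le Csm$ and all $\nu>m'$ we have $H(W;\nu)\ge\binom{\nu-m'+d}d\deg W$. In particular $H(W;\nu)\ge c\,\nu^d\deg W$ for $\nu\ge Csm$.
\end{enumerate}

The next lemma collects the formal properties of $\delta$.

\begin{lemma}\label{lem:delta}
Let $S,S',S_i$ be finite subsets of $A(\Kbar)$.
\begin{enumerate}[label=\rm(\alph*)]
\item If $S$ consists of isolated points of a set cut out in degree $m$, then $S$ imposes independent conditions in every degree $\ge Cm$, and $\delta(S)\le Cm$. In particular $\delta(S)\le C\delta(S')$ if $S\subseteq S'$.
\item $\delta(S\cup S')\le\delta(S)+\delta(S')$, and $\delta(S_1\times\dots\times S_r)\le\max_i\delta(S_i)$ in $A^r$.
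\item $|S\cap W|\le(2\delta(S))^d\deg W$ for $W$ of pure dimension $d$.
\item If $G\subseteq\Stab(S)$ is a subgroup and $k\ge1$, then $\delta(kS+G)\le2k^{4g}\delta(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first claim is (H2) with $d=0$. A finite set imposing independent conditions in degree $\nu$ is defined by forms of degree $\nu+1$, which gives the second. For (b), multiply sections. Part (c) is B\'ezout's theorem.

(d) The set $Z=[k]^{-1}(kS+G)=S+[k]^{-1}G$ is a union of $k^{2g}$ translates of $S$. So it is defined by forms of some degree $m\le2k^{2g}\delta(S)$. For $P\notin kS+G$, a general such form vanishes at no point of $[k]^{-1}P$. Its norm under $[k]$ vanishes on $kS+G$ and not at $P$, and is a section of a bundle algebraically equivalent to $L^{k^{2g-2}m}$.
\end{proof}

\subsection{Packets}
A \emph{packet} is a set $S=\Gi P+G$, where $P\in A(\Kbar)$ and $G$ is a finite subgroup. As $\Gi$ commutes with torsion translations, $S$ is an orbit of $\Gi\times G$, and $\bar S$ is an orbit of $\Gi$. If two points of $S$ differ by a torsion point $\tau$, then $S+\tau=S$. So $S$ is a union of $|\bar S|$ cosets of $\Stab(S)$. All points of $S$ have the same height $\hh(S)$, and $S$ is \emph{non-torsion} if $\hh(S)>0$. The set $\cl_m(S)$ has the same local dimension $d_m(S)$ at all points of $S$.

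Every packet is dense, for the forms of some range of degrees, in a variety to which (H2) applies.

\begin{lemma}\label{lem:env}
Let $S$ be a packet, and $m_0\ge1$, $R\ge2$ integers. There are an integer $m$ with $m_0\le m\le R^gm_0$ and a closed set $W$ of pure dimension $d_m(S)$ such that
$$S\subseteq W\subseteq\cl_{Rm}(S).$$
Moreover the components of $W$ are components of $\cl_m(S)$, and $\Gi\times\Stab(S)$ permutes them transitively.
\end{lemma}

\begin{proof}
As $d_m(S)\in\{0,\dots,g\}$ is non-increasing in $m$, we have $d_m(S)=d_{Rm}(S)$ for some $m=R^im_0$ with $0\le i\le g$. A component of $\cl_{Rm}(S)$ of this dimension through a point of $S$ is then a component of $\cl_m(S)$. Let $W$ be the union of its images under $\Gi\times\Stab(S)$.
\end{proof}

\section{Clusters and determinants}\label{sec:det}

In this section we show that points of small height cannot satisfy many congruences to a high modulus.

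Let $v$ be a place of $\Kbar$ above a prime of $\mathfrak o$ of residue characteristic $\ell$, normalised by $v(\ell)=1$. Let $Z\subset A(\Kbar)$ be finite. Choose a finite extension of $K_v$ over which the points of $Z$ are defined, with valuation ring $\OO$, and primitive coordinate vectors for these points. Normalise lengths of $\OO$-modules so that $\OO/\ell$ has length $1$. For integers $m,t\ge1$ let
$$\lambda_v(Z;m,t)=\text{length of the image of }\ \OO[X_0,\dots,X_N]_m\longrightarrow(\OO/\ell^t)^Z .$$
This does not depend on the choices. It is at most $t|Z|$, and it is monotone and subadditive in $Z$.

The following lemma raises the modulus. Its reduction to monomials is modelled on Lech's inequality \cite{Lec}.

\begin{lemma}\label{lem:power}
For every integer $T\ge1$, $\lambda_v(Z;m,Tt)\le T^{N+1}\lambda_v(Z;m,t)$.
\end{lemma}

\begin{proof}
After enlarging $\OO$ and changing coordinates, $X_0=1$ on $Z$, so we work with polynomials of degree $\le m$ in $N$ variables. Use the graded lexicographic order. Among the polynomials with leading monomial $x^u$ whose values on $Z$ are divisible by $\ell^t$, let $w_t(u)$ be the least valuation of the leading coefficient. Then $\lambda_v(Z;m,t)=\sum_{|u|\le m}w_t(u)$. Write $u=Tu'+u''$ with $0\le u''_i<T$. If $f$ realises $w_t(u')$, then $x^{u''}f^T$ shows that $w_{Tt}(u)\le Tw_t(u')$. Each $u'$ arises from at most $T^N$ exponents $u$.
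\end{proof}

Given $m,t,T$, call $Z$ a \emph{cluster at $v$} if
$$\lambda_v(Z;m,t)\ \le\ \frac{t|Z|}{2T^N}.$$
For a finite set $\Sigma$, let $\mu_v$ be the largest proportion of $\Sigma$ that is a disjoint union of clusters at $v$. Let $\mu$ be the mean of $\mu_{\sigma v}$ over $\sigma\in\Gamma$.

We now bound $\mu$ by the product formula. The spanning set in the proof is of the kind introduced by Baker \cite{Bak} and Looper \cite{Loo}.

\begin{proposition}\label{prop:det}
There is $C_0$, independent of $v,m,t,T$, with the following property. If $\Sigma\ne\emptyset$ imposes independent conditions in degree $m\ge2$, and $\hh\le1/m$ on $\Sigma$, then
$$\mu\,Tt\log\ell\ \le\ C_0\log m.$$
\end{proposition}

\begin{proof}
The map $[2]$ is given by a tuple $\Phi$ of quartic forms over $\mathfrak o$ with no common zero on $\mathcal A$. For a place $w$ and $x\ne0$ in the affine cone over $A$, put $\widehat H_w(x)=\lim_i4^{-i}\log\|\Phi^{(i)}(x)\|_w$. Then $|\widehat H_w-\log\|\cdot\|_w|\le C_w$, with $C_w=0$ above the primes of $\mathfrak o$. The weighted sum of the $\widehat H_w(x)$ over all places is the height $\hh$ of the corresponding point.

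The homogeneous coordinate ring $\mathcal R$ of $A$ is generated over $\Phi^*\mathcal R$ by the monomials of degree at most some $C$. By induction, $\mathcal R_m$ is spanned by products $f=\prod_{0\le i\le\log_4m}u_i\circ\Phi^{(i)}$ with such monomials $u_i$. They have coefficients in $\mathfrak o$, and
$$\log|f(x)|_w\le m\widehat H_w(x)+C\,C_w\log m.$$
Choose $|\Sigma|$ of them such that $\Theta=\det(f_j(x))_{j,\,x\in\Sigma}\ne0$. As $|\Sigma|\le(m+1)^N$, the quantity
$$e_w=\log|\Theta|_w-m\sum_{x\in\Sigma}\widehat H_w(x)$$
is at most $0$ above the primes of $\mathfrak o$, and at most $C|\Sigma|\log m$ above the finitely many other places of $K$.

At $v$ we compute $e_v$ with primitive vectors. Then $v(\Theta)$ is at least the colength in $\OO^\Sigma$ of the module of values of all integral forms of degree $m$. By Lemma \ref{lem:power}, each cluster $Z$ has $\lambda_v(Z;m,Tt)\le Tt|Z|/2$. Hence
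$$v(\Theta)\ \ge\ Tt|\Sigma|-\lambda_v(\Sigma;m,Tt)\ \ge\ \tfrac12\mu_vTt|\Sigma|.$$
The same holds at the conjugates of $v$, which have total weight at least $1/[K:\QQ]$. By the product formula the weighted sum of all $e_w$ is $-m\sum_{x\in\Sigma}\hh(x)\ge-|\Sigma|$. The claim follows.
\end{proof}

\section{Descent to isolated points}\label{sec:descent}

In this section we replace a packet of small height lying on a variety of small degree by a packet with small $\delta$.

The first lemma is a Bogomolov-type statement; compare \cite{Gal}, where a hypothesis on ordinary primes is used. It rests on the inseparability of $[\ell]$ modulo an auxiliary prime $\ell$.

\begin{lemma}\label{lem:coset}
Let $\theta>0$, and let $S,m,R,W$ be as in Lemma \ref{lem:env}. Suppose that $m$ is large in terms of $\theta$, that $R\ge m^\theta$, and that $Rm\,\hh(S)\le1$. If $d=\dim W\ge1$, then $\Stab(W)$ is infinite.
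\end{lemma}

\begin{proof}
Suppose it is finite. By B\'ezout's theorem $\deg W\le Cm^g$. The set $\Stab(W)=\bigcap_{w\in W}(W-w)$ is cut out in degree $\deg W$, so its order is at most $m^C$. Hence there is an odd prime $\ell$ between $m^{\theta/(2g+3)}$ and $2m^{\theta/(2g+3)}$ that does not divide this order, is unramified in $K$, and lies below a prime $\mathfrak l$ of $\mathfrak o$. Put $\nu=\ell^{2g}m$, so that $\ell^2(\nu+1)\le Rm$.

We first bound $H(\ell S;\nu+1)$ from below. By transitivity, two torsion translates of $W$ with a common component are equal. So $W+A[\ell]$ has degree $\ell^{2g}\deg W$. A form of degree $\ell^2\nu$ vanishing on $S+A[\ell]$ vanishes on $W+A[\ell]$, and (H2) gives
$$H(S+A[\ell];\ell^2\nu)\ \ge\ c\,(\ell^2\nu)^d\ell^{2g}\deg W.$$
The space $H^0(L^{\ell^2\nu})$ is the sum of the $\ell^{2g}$ spaces $[\ell]^*H^0(L^\nu\otimes M)$ with $M\in\mathrm{Pic}^0(A)[\ell]$. Multiplying by a section of $L\otimes M^{-1}$ without zeros on $\ell S$ shows that each of them contributes at most $H(\ell S;\nu+1)$ to the left side. So there is $\Sigma\subseteq\ell S$ imposing independent conditions in degree $\nu+1$ with
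$$|\Sigma|\ \ge\ c\,(\ell^2\nu)^d\deg W.$$

Modulo $\mathfrak l$ write $[\ell]=V\circ\mathrm{Fr}$, with $\mathrm{Fr}$ the relative Frobenius. The bundle $V^*L\otimes(L^{(\ell)})^{-\ell}$ is killed by $\mathrm{Fr}^*$, so it lies in $\mathrm{Pic}^0[\ell]$. It is also symmetric, hence trivial. Thus $[\ell]$ is given modulo $\mathfrak l$ by forms of degree $\ell$ in $X_0^\ell,\dots,X_N^\ell$.

Let $v\mid\mathfrak l$, and let $f$ be an integral form of degree $\nu+1$. On $S$, the function $f\circ[\ell]$ is then congruent modulo $\ell$ to a linear combination of $\ell$-th powers of integral forms of degree $\ell(\nu+1)$. The values of the latter forms on $S$ make up a free module of rank at most $H(W;\ell(\nu+1))$, and the $\ell$-th power map is additive modulo $\ell$. By (H1),
$$\lambda_v(\Sigma;\nu+1,1)\ \le\ C(\ell\nu)^d\deg W\ \le\ C|\Sigma|/\ell.$$
So for any fixed $T$ and large $m$, the set $\Sigma$ is a cluster at every $v\mid\mathfrak l$, with $t=1$. Proposition \ref{prop:det} gives $T\log\ell\le C_0\log(\nu+1)$. This is false if $T$ is large in terms of $\theta$.
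\end{proof}

Next we show that abelian subvarieties have complements that are controlled uniformly.

\begin{lemma}\label{lem:compl}
There is a finite set $\mathcal B$ of abelian subvarieties of $A$ with the following property. For every abelian subvariety $B$ there is $B'\in\mathcal B$ such that $B+B'=A$, the group $B\cap B'$ is finite, and $\hh(x')\le4\hh(x+x')$ for $x\in B$, $x'\in B'$.
\end{lemma}

\begin{proof}
Give $A(\Kbar)\otimes\mathbb R$ the norm $\hh^{1/2}$, and the finite-dimensional algebra $\End(A)\otimes\mathbb R$ the operator norm. The projection $e_B\in\End(A)\otimes\QQ$ onto $B$ along its $L$-orthogonal complement $B^\perp$ is orthogonal, so has norm at most $1$. Hence there are finitely many $B_0$ such that every $e_B$ is within $1/2$ of some $e_{B_0}$. Put $B'=B_0^\perp$. As $e_B+(1-e_{B_0})$ is invertible, $B+B'=A$. For $x\in B$ and $x'\in B'$ we have $\|x+x'\|\ge\|(1-e_B)x'\|\ge\|x'\|/2$. In particular $B\cap B'$ has only torsion points, so it is finite.
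\end{proof}

Combining the two lemmas gives the descent. For $\psi\in\End(A)\otimes\QQ$, we write $\dim\ker\psi$ for the dimension of the kernel of a positive multiple of $\psi$ lying in $\End(A)$.

\begin{proposition}\label{prop:descent}
Let $0<\eta\le1$, and let $\Delta$ be large in terms of $\eta$. Let $S$ be a packet with $\hh(S)\le\Delta^{-1-\eta}$ and $d_\Delta(S)\le d$. Then there is a packet $S'$ such that:
\begin{enumerate}[label=\rm(\alph*)]
\item $\delta(S')\le\Delta^{1+\eta}$ and $\hh(S')\le4^g\,\hh(S)$;
\item $\bar S'=\psi(\bar S)$ for some $\psi\in\End(A)\otimes\QQ$ with $\dim\ker\psi\le d$;
\item if $\sigma\in\Gamma$ stabilises $S$ and fixes the torsion of order prime to $p$, then $\sigma$ stabilises $S'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:env} with $m_0=\lfloor\Delta\rfloor$ and $R=\lceil\Delta^{\eta/(g+1)^2}\rceil$. If $\dim W=0$, then $\delta(S)\le Cm$ and we stop. Otherwise Lemma \ref{lem:coset} gives an abelian subvariety $B$ of dimension $b\ge1$ with $S+B\subseteq X:=\cl_m(S)$. Let $B'\in\mathcal B$ be its complement, let $\pi\colon A\to A/B'$ be the quotient map, and fix $P\in S$.

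A component of $X$ not containing $P+B$ meets $P+B$ in a set whose image under $\pi$ is not dense. A component containing $P+B$ has dimension at most $\dim W$ and maps onto $A/B'$, so its general fibre has dimension at most $\dim W-b$. The torsion of order prime to $p$ is Zariski dense. So there is such a torsion point $\tau$ for which $X\cap(B'+\tau)$ has dimension at most $\dim W-b$ at a point $Q\in(P+B)\cap(B'+\tau)$. Put
$$S_1=(S+B)\cap(B'+\tau)=\Gi Q+\bigl((\Stab(S)+B)\cap B'\bigr).$$
This packet satisfies (c) and $\hh(S_1)\le4\hh(S)$, and $\bar S_1$ is the projection of $\bar S$ to $B'$ along $B$. Since $\mathcal B$ is finite and $m$ is large, $B'+\tau$ is cut out in degree $m$. So $d_m(S_1)\le\dim W-b$.

Now repeat with $S_1$ and $m_0=m$. The dimensions $b$ add up to at most $\min\{d,g\}$, so there are at most $g+1$ rounds. Throughout, $m\le R^{g(g+1)}\Delta$. For large $\Delta$ this justifies each use of Lemma \ref{lem:coset}, and it gives (a).
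\end{proof}

In the next form of the descent, the bound for $\dim\ker\psi$ does not involve $\dim A$.

\begin{corollary}\label{cor:dilute}
Let $\kappa>0$ and $0<\eta\le1$, and let $\Delta$ be large. Let $S$ be a packet with $\hh(S)\le\Delta^{-1-\eta}$ that is covered by at most $\Delta^\kappa$ finite sets $S_i$ with $\delta(S_i)\le\Delta$. Then the conclusion of Proposition \ref{prop:descent} holds with $d=3\kappa/\eta$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:env} with $m_0=\lceil\Delta^{1+\eta/3}\rceil$ and a large constant $R$. Put $d'=\dim W$. By (H2) and Lemma \ref{lem:delta}(c),
$$c\,(Rm)^{d'}\deg W\le H(W;Rm)=H(S;Rm)\le|S|\le\Delta^\kappa(2\Delta)^{d'}\deg W.$$
For $R$ large this gives $d'\le3\kappa/\eta$. Apply Proposition \ref{prop:descent} with $m$ and $\eta/4$ in place of $\Delta$ and $\eta$.
\end{proof}

\section{The torsion tower at \texorpdfstring{$\p$}{p}}\label{sec:tower}

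In this section we filter the part of $K_{\tors}$ that ramifies at $\p$, and define the gap of a packet.

\subsection{The filtration}
Let $\rho\colon\Gamma\to1+p^2\End(T_pA)$ be the representation on the Tate module. For a place $v\mid\p$ of $\Kbar$, let $\Gamma_v\supset I_v$ be its decomposition and inertia groups. The scalar Frobenius has the following consequence.

\begin{lemma}\label{lem:local}
The group $\rho(I_v)$ is open in $\rho(\Gamma_v)$, and it contains an open subgroup of the scalars $\ZZ_p^\times$.
\end{lemma}

\begin{proof}
The representation $V=T_pA\otimes\QQ$ of $\Gamma_v$ is crystalline, and the linear Frobenius on $D_{\mathrm{cris}}(V^\vee)$ is induced by the Frobenius of the reduction \cite{Fon}. So it is the scalar $q$, and on $D_{\mathrm{cris}}$ of $V^{i,j}=V^{\otimes i}\otimes(V^\vee)^{\otimes j}$ it is $q^{j-i}$. Let $\mathbf H\supset\mathbf H_I$ be the Zariski closures of $\rho(\Gamma_v)$ and $\rho(I_v)$.

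Spaces $V^{i,j}$ with different values of $j-i$ have no common non-zero subquotient. So every $\mathbf H$-stable subspace of a sum of such spaces is stable under the scalars of $\mathrm{GL}(V)$. By Chevalley's theorem, $\mathbf H$ contains the scalars.

A representation of $\mathbf H/\mathbf H_I$ is an unramified subquotient of such a sum. Its slopes are zero, so its crystalline Frobenius is the identity, and it is trivial. Hence $\mathbf H=\mathbf H_I$. By Sen \cite{Sen73}, the image of inertia in a Hodge--Tate representation is open in the group of $\QQ_p$-points of its Zariski closure. Both claims follow.
\end{proof}

The $\ZZ_p$-span of the sets $\log\rho(I_v)$, for all $v\mid\p$, is stable under conjugation by $\rho(\Gamma)$. So it is a lattice in an ideal of the Lie algebra of $\rho(\Gamma)$. Multiplying it by a large power of $p$, we get a lattice $\Lambda$ with $[\Lambda,\Lambda]\subseteq p^2\Lambda$. Then $\mathcal U_n=\exp(p^n\Lambda)$ is a uniform pro-$p$ group with Frattini subgroup $\mathcal U_{n+1}$ \cite[Ch.~9]{DDMS}. By Nakayama's lemma there are places $v_j\mid\p$ and elements $\gamma_j\in I_{v_j}$, for $1\le j\le J$, such that the $\log\rho(\gamma_j)$ form a basis of $\Lambda$. For $n\ge0$ put
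$$\Gamma_n=\{\sigma\in\Gamma:\ \rho(\sigma)\in\mathcal U_n,\ \sigma\text{ fixes the torsion of order prime to }p\}.$$
Inertia above $\p$ fixes the torsion of order prime to $p$. With Lemma \ref{lem:local}, this gives the following.
\begin{enumerate}[label=(T\arabic*)]
\item $\Gamma_n$ is normal in $\Gamma$, $\Gamma_n/\Gi\cong\mathcal U_n$, and $[\Gamma_n:\Gamma_{n+1}]=p^J$. The group $\Gamma_n$ is topologically generated by $\Gi$ and the $\gamma_j^{p^n}$.
\item Some $z\in\Gamma_0$ acts on $A[p^\infty]$ as an integer $\zeta>1$. It is central in $\Gamma/\Gi$.
\item $\Gamma_v\cap\rho^{-1}(\mathcal U_n)$ is open in $\Gamma_v$.
\end{enumerate}

The top layers of the tower satisfy a congruence that is uniform in $n$.

\begin{lemma}\label{lem:sen}
For every $k\ge1$ there is $\vartheta>0$ with the following property. Let $n\ge k$, let $v\mid\p$, and let $\sigma\in I_v\cap\Gamma_{n-k}$. Then $v(\sigma y-y)\ge\vartheta$ for every $v$-integral $y$ fixed by $\Gamma_n$.
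\end{lemma}

\begin{proof}
As all $v\mid\p$ are conjugate, we may fix $v$. Put $\mathcal I=\rho(I_v)$ and $\mathcal I(n)=\mathcal I\cap\mathcal U_n$. For large $n$ we have $\mathcal I(n)=\exp(p^n(\Lambda\cap\operatorname{Lie}\mathcal I))$. Sen's theorem \cite{Sen72} compares this Lie filtration with the upper ramification filtration:
$$\mathcal I^{\,ne+C}\subseteq\mathcal I(n)\subseteq\mathcal I^{\,ne-C},$$
where $e$ is the absolute ramification index of $\p$. The element $y$ lies in the extension of $K_\p^{\mathrm{ur}}$ with group $\mathcal G=\mathcal I/\mathcal I(n)$, and $\sigma$ maps to $\mathcal G^u$ for $u=(n-k)e-C$. For large $n$, the corresponding lower index is $\int_0^u[\mathcal G:\mathcal G^w]\,dw\ge[\mathcal G:\mathcal G^{u-1}]$. So $v(\sigma y-y)\ge1/(e|\mathcal G^{u-1}|)$, and Sen's theorem gives $|\mathcal G^{u-1}|\le p^{J(k+C)}$. For the finitely many other $n$, use $v(\sigma y-y)\ge1/(e|\mathcal G|)$.
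\end{proof}

Let $\mathcal E_n\subseteq\End(T_pA)$ be the $\ZZ_p$-algebra generated by $\mathcal U_n$. It has rank at most $4g^2$, and it varies slowly with $n$.

\begin{lemma}\label{lem:order}
For all $n\ge0$, $p^{16g^3}\mathcal E_n\subseteq\mathcal E_{n+1}$.
\end{lemma}

\begin{proof}
Let $\alpha\in\mathcal U_n$ and $Y=\alpha^p-1$. The binomial series $\alpha=\sum_i\binom{1/p}iY^i$ is a convergent series in $Y/p^2\in p\End(T_pA)$ with coefficients in $\ZZ_p$. By the Cayley--Hamilton theorem, $p^{4g}\alpha\in\ZZ_p[Y]\subseteq\mathcal E_{n+1}$. The algebra $\mathcal E_n/p\mathcal E_n$ has dimension at most $4g^2$, so it is spanned by products of at most $4g^2$ such elements $\alpha$. By Nakayama's lemma, so is $\mathcal E_n$.
\end{proof}

\subsection{Levels and the gap}\label{sec:levels}
For a packet $S$, let $n(S)$ be the least $n$ such that $\Gamma_n$ stabilises $S$, and $\bar n(S)$ the least $n$ such that $\Gamma_n$ stabilises $\bar S$. Put
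$$\gap(S)=n(S)-\bar n(S)\ \ge\ 0.$$
The group $\Gamma_0$ permutes the packets through a pro-$p$ quotient. So by (T1) we have:
\begin{enumerate}[label=(T4)]
\item The number of images of $S$ under the powers of $\gamma_j$ is a power of $p$, and its maximum over $j$ is $p^{n(S)}$. The same holds for $\bar S$ and $\bar n(S)$.
\end{enumerate}

Let $S_0=\Gi P$ be a single orbit, $G_0=\Stab(S_0)$ and $\bar n=\bar n(S_0)$. For $\sigma\in\Gamma_{\bar n}$, the point $\sigma P$ differs from a point of $S_0$ by torsion. Hence
\begin{equation}\label{eq:cocycle}
\sigma S_0=S_0+\xi(\sigma),\qquad\xi(\sigma)\in A_{\tors}/G_0 .
\end{equation}
It follows that $\Gamma_{\bar n}$ stabilises $G_0$, and that $\xi$ is a continuous cocycle on $\Gamma_{\bar n}/\Gi$. Its prime-to-$p$ part is a homomorphism on a pro-$p$ group, so its values have $p$-power order.

The gap can be closed by adding translates. It is essential that the constant below does not depend on $r$.

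\begin{lemma}\label{lem:sat}
There is $\kappa_0>0$ with the following property. For every $r\ge1$ and every packet $S\subset A^r$, there is a packet $S^+$ with $\bar S^+=\bar S$ and $\gap(S^+)=0$ that is covered by at most $p^{\kappa_0\gap(S)}$ translates of $S$.
\end{lemma}

\begin{proof}
Write $n=n(S)$, $\bar n=\bar n(S)$ and $s=n-\bar n$. Take $P\in S$, and let $S_0,G_0,\xi$ be as above. The group generated by the values of a cocycle on $\mathcal U_i$ is the $\mathcal E_i$-module generated by its values at $J$ generators. So it is generated as a group by $h=4g^2J$ elements, whatever $r$ is.

Let $G_1/G_0$ be the group generated by $\xi(\Gamma_n)$. As $\Gamma_n$ stabilises $S$, we have $G_1\subseteq\Stab(S)$, and so $S_0+G_1\subseteq S$. Put $G_2/G_0=\mathcal E_{\bar n}\cdot(G_1/G_0)$. This group also has $h$ generators, so $[G_2:G_1]\le p^{16g^3sh}$ by Lemma \ref{lem:order}.

Modulo $G_2$ the cocycle $\xi$ vanishes on $\Gamma_n$, so $p^{Js}\xi$ is a coboundary. As $A^r_{\tors}$ is divisible, there is a torsion point $\tau$ such that the cocycle of $S_0+\tau$ is killed by $p^{Js}$ modulo $G_2$. Its values generate a $\Gamma_{\bar n}$-stable group $G_3/G_2$ of order at most $p^{Jsh}$. The packet $S^+=S_0+\tau+G_3$ is stable under $\Gamma_{\bar n}$, and it is a union of $[G_3:G_1]$ translates of $S_0+G_1$. Take $\kappa_0=h(J+16g^3)$.
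\end{proof}

\section{The growing congruence}\label{sec:cong}

In this section we extend the growing congruence of \cite{Mel} to every dimension, and bound the height of packets without gap.

Let $v\mid\p$, let $S$ be a finite set, and let $G\subseteq\Stab(S)$ be a subgroup. The quotient map $\pi\colon A\to A/G$ extends to an isogeny $\mathcal A\to\mathcal A'$ of abelian schemes over the valuation ring of $v$. Embed $\mathcal A'$ in a projective space. For $\vartheta>0$, call a point $P$ \emph{$\vartheta$-close to $(S,G)$} if every integral form vanishing on $\pi(S)$ has valuation at least $\vartheta$ at a primitive vector for $\pi(P)$. This condition depends only on the ideal sheaf of the closure of $\pi(S)$ in $\mathcal A'$.

Multiplication by $p$ turns this weak congruence into a strong one. The proof uses the ghost components of Witt vectors.

\begin{lemma}\label{lem:witt}
Let $Z$ be a finite set of points that are $\vartheta$-close to $(S,G)$, and let $b\ge0$ be an integer with $p^b\vartheta\ge1$. Then for all $m,t\ge1$,
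$$\lambda_v\bigl(p^{t+b}Z+G;\,m,t\bigr)\ \le\ t|S|.$$
\end{lemma}

\begin{proof}
Work over a sufficiently large discrete valuation ring $\OO$ as in \S\ref{sec:det}. Let $\mathcal R$ be the semilocal ring of $\mathcal A'$ at a finite $[p]$-stable set of closed points containing the reductions of $\pi(S)$ and $\pi(Z)$. The corresponding semilocal ring of $\mathcal A$ is free of rank $|G|$ over $\mathcal R$. So it suffices to show that the image of $[p^{t+b}]^*\mathcal R$ in $(\OO/p^t)^{\pi(Z)}$ has length at most $tD'$, where $D'=|\pi(S)|$.

Let $\mathcal W_j$ be the $\OO$-span of the elements $p^if^{p^{j-i}}$ with $f\in\mathcal R$ and $0\le i\le j$. It is a ring, and $p\mathcal W_j\subseteq\mathcal W_{j+1}\subseteq\mathcal W_j$. The $p$-th power map on $\mathcal W_j$ is additive modulo $p\mathcal W_j$, and it sends each generator into $\mathcal W_{j+1}$. Hence it sends $\mathcal W_j$ into $\mathcal W_{j+1}$. By induction, for $j\ge1$ the map
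\begin{equation}\label{eq:additive}
\mathcal R\to\mathcal W_j/p\mathcal W_{j-1},\qquad f\mapsto f^{p^j},
\end{equation}
is additive. Its image spans the target.

Over $\OO/p$ the map $[p]$ factors through the relative Frobenius, so $[p]^*\mathcal R\subseteq\mathcal W_1$. Then $[p]^*(p^if^{p^{j-i}})\in p^i\mathcal W_{1+j-i}\subseteq\mathcal W_{j+1}$. Hence $[p^j]^*\mathcal R\subseteq\mathcal W_j$ for all $j$.

Take $j=t+b$, and filter $\mathcal W_j$ by the modules $p^i\mathcal W_{j-i}$ for $0\le i\le t$. The last one vanishes modulo $p^t$. Let $I\subset\mathcal R$ be the ideal of $\pi(S)$. Then $\mathcal R/I$ is free of rank $D'$ over $\OO$; lift a basis to $e_1,\dots,e_{D'}$. For $i<t$, the $i$-th graded piece is killed by $p$. By \eqref{eq:additive} it is spanned by the $p^ie_k^{p^{j-i}}$ and by the $p^if^{p^{j-i}}$ with $f\in I$. On $\pi(Z)$ the latter have valuation at least $i+p^{t-i}\ge t$. So each of the $t$ pieces contributes length at most $D'$.
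\end{proof}

We now combine this with Proposition \ref{prop:det}.

\begin{proposition}\label{prop:key}
Let $0<\eta\le1$, and let $\Delta$ be large in terms of $\eta$. Every non-torsion packet $S$ with $\gap(S)=0$ and $\delta(S)\le\Delta$ satisfies $\hh(S)>\Delta^{-1-\eta}$.
\end{proposition}

\begin{proof}
Suppose not. Put $\theta=\eta/(4g+3)$ and $t=\lceil\theta\log_p\Delta\rceil$. Fix an integer $T>2C_0J/\theta$, and then $k$ with $M:=p^k\ge2T^N$. Put $n=n(S)=\bar n(S)$, and let $G$ be the $p$-part of $\Stab(S)$. For every $j$, the set $p^jS+G$ is a packet with the same stabiliser and cardinality as $S$.

We shall construct a set $\Sigma$ such that
\begin{equation}\label{eq:sigma}
\delta(\Sigma)\le Cp^{4gt}\Delta,\qquad\hh\le Cp^{2t}\,\hh(S)\ \text{ on }\Sigma,\qquad\mu\ge1/J,
\end{equation}
where $\mu$ refers to the places above $\p$, to $t$ and $T$, and to any $m$. Then $\Sigma$ imposes independent conditions in a degree $m\le Cp^{4gt}\Delta\le\Delta^2$. Also $m\hh\le C\Delta^{(4g+2)\theta-\eta}\le1$ on $\Sigma$. So Proposition \ref{prop:det} gives $T\theta/J\le2C_0$, a contradiction.

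\emph{Case 1: $n<k$.} For $v\mid\p$, let $F_v/K_\p$ be the finite extension fixed by $\Gamma_v\cap\rho^{-1}(\mathcal U_k)$, as in (T3). Let $\varpi$ be a uniformiser and $f$ the residue degree; neither $f$ nor $\vartheta=v(\varpi)$ depends on $v$. A Frobenius element $\phi_v$ over $F_v$ acts as $q^f$ on the torsion of order prime to $p$, and $\rho(\phi_v)\in\mathcal U_k$. So its class modulo $\Gamma_k$ does not depend on $v$, and neither do the packets $S_i=\phi_v^{-i}S$. They all have the same stabiliser.

The group $G$ is defined over $F_v$, so we may take $\mathcal A'$ and its embedding over the valuation ring of $F_v$. Its reduction has Frobenius $[q^f]$. The inertia group of $F_v$ lies in $\Gamma_k$, so the ideal of $\pi(S)$ is generated by integral forms $U$ over $F_v^{\mathrm{ur}}$. Let $x$ be a primitive vector for a point of $\pi(S_i)$, and put $Q=q^{2fi}$. Then
$$U(x_0^Q,x_1^Q,\dots)\equiv\bigl((\phi_v^{-i}U)(x)\bigr)^Q=0\pmod\varpi.$$
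So the points of $q^{fi}S_i$ are $\vartheta$-close to $(S,G)$. With $b$ as in Lemma \ref{lem:witt}, put
$$\Sigma=\bigcup_{0\le i<M}\bigl(p^{t+b}q^{fi}S_i+G\bigr).$$
These packets have different heights, so $|\Sigma|=M|S|$. By Lemma \ref{lem:witt}, $\Sigma$ is a cluster at every $v\mid\p$. The other bounds in \eqref{eq:sigma} follow from Lemma \ref{lem:delta}(b),(d).

\emph{Case 2: $n\ge k$.} By Lemma \ref{lem:order}, $G$ has index at most $C$ in $\mathcal E_{n-k}G$. Replace $S$ by $S+\mathcal E_{n-k}G$. This preserves $n(S)$ and $\bar n(S)$, and now $\delta(S)\le C\Delta$ and $\Gamma_{n-k}$ stabilises $\Stab(S)$. Take $\vartheta$ from Lemma \ref{lem:sen} and $b$ from Lemma \ref{lem:witt}. Let $\mathcal F$ be the set of packets $p^{t+b}S'+G$, where $S'$ runs over the $\Gamma_{n-k}$-conjugates of $S$. Distinct members of $\mathcal F$ are disjoint, and $|\mathcal F|\le p^{Jk}$. Their union $\Sigma$ satisfies the first two bounds in \eqref{eq:sigma}.

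Let $\tau\in\Gamma$ and $j\le J$. Put $v=\tau v_j$ and $\sigma=\tau\gamma_j^{p^{n-k}}\tau^{-1}\in I_v\cap\Gamma_{n-k}$. We may take $\mathcal A'$ and its embedding over a ring fixed by $\Gamma_{n-k}$. The ideal of $\pi(S')$ is generated by integral forms $U$ with coefficients fixed by $\Gamma_n$. By Lemma \ref{lem:sen}, the coefficients of $\sigma^iU-U$ have valuation at least $\vartheta$. So the points of every $\sigma^iS'$ are $\vartheta$-close to $(S',G)$. By Lemma \ref{lem:witt}, the union of any orbit of $\sigma$ on $\mathcal F$ of length $M$ is a cluster at $v$.

For fixed $\tau$, the elements $\tau\gamma_j^{p^{n-1}}\tau^{-1}$ generate $\Gamma_{n-1}$ topologically modulo $\Gi$. Since $\bar n(S')=n$, one of them moves $\bar S'$. For this $j$, the $\sigma$-orbit of $p^{t+b}S'+G$ has length exactly $M$. Hence $\sum_j\mu_{\tau v_j}\ge1$, and averaging over $\tau$ gives $\mu\ge1/J$.
\end{proof}

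\section{Closing the gap and the proof of Theorem \ref{thm:main}}\label{sec:gap}

In this section we remove the hypothesis on the gap by passing to high powers of $A$.

\subsection{Tuples whose level survives projection}
For an abelian subvariety $B\subseteq A^r$, the group $\operatorname{Hom}(B,A)$ has rank at most $4g\dim B$. So, for $y\in A^r(\Kbar)\otimes\QQ$ and $\psi\in\End(A^r)\otimes\QQ$,
\begin{equation}\label{eq:rank}
\psi(y)\ne0\quad\text{if }y\text{ has $\QQ$-linearly independent coordinates and }\dim\ker\psi<r/(4g).
\end{equation}

The next lemma will limit how far the level can fall under repeated descents.

\begin{lemma}\label{lem:top}
Let $S$ be a packet with $|\bar S|\le D$, and let $r\ge1$. Let $s$ be an integer with $p^s>2rD^2$, and suppose $\bar n=\bar n(S)\ge2s$. Then there is an $r$-tuple $y$ of $\Gamma_0$-conjugates of a point of $\bar S$ such that $\Gamma_{\bar n-s}$ does not stabilise $\Gi\psi(y)$ whenever $\dim\ker\psi<r/(4g)$.
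\end{lemma}

\begin{proof}
We may take $D$ to be an integer. By (T4), $\bar S$ has $p^{\bar n}$ images under the powers of some $\sigma=\gamma_j$. So it has $p^s$ images under the powers of $\gamma=\sigma^{p^{\bar n-s}}$. Fix $x\in\bar S$ and put $\mathcal D=\gamma\bar S-x$.

We claim that for $u\in\mathcal D$ the vectors $\sigma^iu$, $0\le i\le rD^2$, are linearly independent. If not, the $\sigma^iu$ span a $\QQ$-space of dimension at most $rD^2$. The $p$-part of the order of $\sigma$ on it is then at most $2rD^2<p^{\bar n-s}$. By (T4), $\gamma$ stabilises $\Gi u$, which has at most $D^2$ elements. Write $u=\gamma'x-x$ with $\gamma'\in\gamma\Gi$. Then $\gamma'^{\,k}u=u$ for some $1\le k\le D^2$. So $\gamma'^{\,k}$ fixes $\gamma'^{\,k}x-x=\sum_{i<k}\gamma'^{\,i}u$. As $x$ has a finite orbit, this forces $\gamma'^{\,k}x=x$. Then $p^s\mid k$, a contradiction.

Now choose $k_1,\dots,k_r$ in turn. The span of the sets $\sigma^{k_j}\mathcal D$ with $j<i$ has dimension less than $rD$. By the claim, for each $u\in\mathcal D$ it contains $\sigma^ku$ for fewer than $rD$ values $k\in[0,rD^2]$. So it is disjoint from $\sigma^{k_i}\mathcal D$ for some $k_i$. Put $y=(\sigma^{k_i}x)_i$. For every $\gamma'\in\gamma\Gi$, the $i$-th coordinate of $\gamma'y-y$ lies in $\sigma^{k_i}\mathcal D$. These coordinates are therefore independent, and \eqref{eq:rank} gives $\gamma'\psi(y)\ne\psi(y)$. Thus $\gamma\in\Gamma_{\bar n-s}$ does not stabilise $\Gi\psi(y)$.
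\end{proof}

\subsection{A bound for all packets}
We can now bound the height of any packet in terms of $\delta$.

\begin{theorem}\label{thm:packet}
For every $\varepsilon>0$ there is $c>0$ such that every non-torsion packet satisfies $\hh(S)\ge c\,\delta(S)^{-1-\varepsilon}$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:delta}(a) we may assume that $S=\Gi P$ is a single orbit. Let $\varepsilon\le1$. It suffices to derive a contradiction from
$$\delta(S)\le\Delta,\qquad0<\hh(S)\le\Delta^{-1-\varepsilon},$$
when $\Delta$ is large. Put $G=\Stab(S)$ and $\bar n=\bar n(S)$. By Lemma \ref{lem:delta}(c), $|S|\le D:=\Delta^{g+1}$. A finite subgroup of $\mathrm{GL}_r(\QQ)$ has order at most $3^{r^2}$. So $\bar S$ contains $r+1$ independent vectors if $|\bar S|>3^{r^2}$. We treat three classes of packets in turn, each for all powers of $A$.

\emph{Step 1: $|\bar S|$ is at most a constant $k$.} Let $z,\zeta$ be as in (T2), and put $S_1=\Gi(zP-\zeta P)+G$. It lies in the difference set $Y=zS-\zeta S$, a union of at most $k^2$ cosets of $G$. So $\delta(S_1)\le C\Delta$. Also $0<\hh(S_1)\le C\hh(S)$, because $\zeta>1$.

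For $\sigma\in\Gamma_{\bar n}$, \eqref{eq:cocycle} gives $\sigma zS=z\sigma S=zS+\zeta\xi(\sigma)$, so that $\sigma Y=Y$. By (T4), $p^{n(S_1)}\le k^2p^{\bar n}$.

Conversely, let $\sigma\in\Gamma_0$ stabilise $\bar S_1$. It stabilises each $z^i\bar S_1$, so $\sigma^{(k^2)!}$ fixes each vector $z^i(z-\zeta)\bar P$. As $z$ has finite order on the span of the $z^i\bar P$, the point $\bar P$ is a linear combination of these vectors. So $\sigma^{(k^2)!}$ fixes $\bar P$, and $p^{\bar n}\le(k^2)!\,p^{\bar n(S_1)}$ by (T4). Thus $\gap(S_1)\le C$. The packet $S_1^+$ of Lemma \ref{lem:sat} contradicts Proposition \ref{prop:key}.

\emph{Step 2: the elements of $\bar S$ have sum zero.} The image of $S$ in $A/G$ consists of $|\bar S|$ points, whose sum is torsion. After translating $S$ by a torsion point, this sum is zero. Then $|\bar S|\,\xi=0$, so $\xi$ takes at most $D^{2g}$ values. By (T4), $p^{\gap(S)}\le D^{2g}$.

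We fix parameters in the following order:
$$\kappa=2g^2+7g+7,\qquad\eta=\frac{\varepsilon}{4\kappa_0},\qquad I=\Bigl\lfloor\frac\kappa\eta\Bigr\rfloor+1;$$
then $\eta'>0$ with $(1+\eta')^{I+1}\le1+\varepsilon/4$; then $d=3\kappa_0\kappa/\eta'$; then an integer $r>4gId$. Let $\Delta$ be large in terms of all these. By Step 1 we may assume $|\bar S|>3^{r^2}$.

Let $s$ be least with $p^s>2rD^2$, so that $p^s\le\Delta^{2g+3}$. If $\bar n\ge2s$, take $y$ from Lemma \ref{lem:top}. Otherwise let $y$ consist of $r$ independent vectors of $\bar S$. Lift $y$ to a tuple of $\Gamma_0$-conjugates of $P$, and let $S_0\subset A^r$ be its $\Gi$-orbit. In both cases:
\begin{equation}\label{eq:floor}
\text{if }\bar S'=\psi(\bar S_0)\text{ and }\dim\ker\psi\le Id,\text{ then }S'\text{ is non-torsion and }\bar n(S')\ge\bar n-2s.
\end{equation}
The packet $S_0$ lies in a product of conjugates of $S$, so $\delta(S_0)\le C\Delta$. The group $\Gamma_{n(S)}$ stabilises each of these conjugates. Each of its elements acts on their union with an order whose $p$-part is at most $|S|$. So (T4) gives $p^{n(S_0)}\le Dp^{n(S)}$, and hence
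\begin{equation}\label{eq:range}
n(S_0)-(\bar n-2s)\ \le\ \kappa\log_p\Delta .
\end{equation}

Put $\Delta_i=\Delta^{(1+\eta')^{i+1}}$. For $0\le i\le I$ we construct packets $S_i\subset A^r$ with
$$\delta(S_i)\le\Delta_i,\qquad\hh(S_i)\le C\hh(S),\qquad n(S_i)\le n(S_0)-i\eta\log_p\Delta,$$
and with $\bar S_i=\psi_i(\bar S_0)$ for some $\psi_i$ with $\dim\ker\psi_i\le id$. Suppose that $S_i$ is given and $i<I$. If $p^{\gap(S_i)}\le\Delta^\eta$, then $S_i^+$ is a non-torsion packet without gap, and $\delta(S_i^+)\le C\Delta^{1+\varepsilon/2}$. This contradicts Proposition \ref{prop:key} for $A^r$. Together with \eqref{eq:floor} and \eqref{eq:range}, this shows
$$\Delta^\eta<p^{\gap(S_i)}\le\Delta^\kappa.$$
So $S_i^+$ is covered by at most $\Delta_i^{\kappa_0\kappa}$ translates of $S_i$. Apply Corollary \ref{cor:dilute} to $S_i^+$, with $\Delta_i$, $\kappa_0\kappa$ and $\eta'$, and call the result $S_{i+1}$. By Proposition \ref{prop:descent}(c),
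$$n(S_{i+1})\le n(S_i^+)=\bar n(S_i)<n(S_i)-\eta\log_p\Delta.$$
The other conditions follow from (a) and (b) of that proposition. Since $I\eta>\kappa$, the packet $S_I$ contradicts \eqref{eq:floor} and \eqref{eq:range}.

\emph{Step 3: the general case.} Fix $r>36g(g+1)/\varepsilon$. By Step 1 we may assume that $S$ contains points $P_0,\dots,P_r$ with independent images in $\bar S$. Let $S_1\subset A^r$ be the $\Gi$-orbit of $(P_i-P_0)_{1\le i\le r}$. It is covered by $|S|\le\Delta^{g+1}$ translates of $S^r$, and $\hh(S_1)\le4r\hh(S)$. The elements of $\bar S_1$ have sum zero, because all the $\bar P_i$ have the same mean over $\Gi$.

Corollary \ref{cor:dilute} with $\eta=\varepsilon/3$ gives a packet $S'$ with $\delta(S')\le\Delta^{1+\varepsilon/3}$, $\hh(S')\le C\hh(S)$ and $\bar S'=\psi(\bar S_1)$, where $\dim\ker\psi\le9(g+1)/\varepsilon$. It is non-torsion by \eqref{eq:rank}, and the elements of $\bar S'$ have sum zero. This contradicts Step 2 for $A^r$ and $\varepsilon/3$.
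\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first show that, for $Q\in A(\Kbar)$ and $\Delta\ge1$,
\begin{equation}\label{eq:final}
d_\Delta(\Gi Q)<g(Q)\quad\Longrightarrow\quad\hh(Q)\ge c\,\Delta^{-1-\varepsilon}.
\end{equation}
We may assume that $\varepsilon\le1$, that $\Delta$ is large, and that $\hh(Q)\le\Delta^{-1-\varepsilon}$. Apply Proposition \ref{prop:descent} with $\eta=\varepsilon/3$. The resulting packet $S'$ is non-torsion, since $\dim\ker\psi<g(Q)$. Theorem \ref{thm:packet} gives $4^g\hh(Q)\ge c\,\Delta^{-(1+\varepsilon/3)^2}$, which proves \eqref{eq:final}.

For (ii), take $Q=P$ and $\Delta=\omega(P)$.

For (i), let $B$ be the identity component of the smallest algebraic subgroup containing $P$, and let $B'\in\mathcal B$ be its complement. Choose an endomorphism $\alpha$, depending only on $B'$, whose kernel has identity component $B'$. Put $Q=\alpha(P)$. Then $\hh(Q)\le C\hh(P)$, and $g(Q)=g(P)=\dim\alpha(A)$. Since $|\Gi Q|\le D_{\tors}$, some form of degree at most $CD_{\tors}^{1/g(P)}$ vanishes on $\Gi Q$ but not on $\alpha(A)$. Only finitely many $\alpha$ occur, so \eqref{eq:final} applies with $\Delta=CD_{\tors}^{1/g(P)}$.
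\end{proof}

\section{Galois groups and the proof of Theorem \ref{thm:ell}}\label{sec:groups}

In this section we apply Theorem \ref{thm:main} to tuples of conjugates of a point on an elliptic curve $E$. This way of using a higher-dimensional bound goes back to Amoroso and David \cite{AD}.

A finite Galois extension of $K$ and an isogeny do not increase $D$ or $a(P)$, and they change $D_0$ and $\hh$ by bounded factors. So we assume that $\mathfrak O=\End(E)$ is defined over $K$ and is the maximal order of $\Bbbk=\mathfrak O\otimes\QQ$. Let $P$ be non-torsion. Put $X=\Gamma\bar P$, $n=|X|=D_0$ and $G=\Stab(\Gi P)$. All points of $P+G$ are conjugate to $P$, so $D\ge n|G|$.

\subsection{Removing division points}
The first lemma allows us to assume that $D$ is polynomial in $n$.

\begin{lemma}\label{lem:kummer}
There is $\beta\in\mathfrak O\setminus\{0\}$ such that $P'=\beta P$ satisfies
$$[K(P'):K]\,\hh(P')\le C\,D\,\hh(P),\qquad\hh(P')\ge c\,n^{-10}.$$
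\end{lemma}

\begin{proof}
Let $\mathfrak E=\End_{\mathfrak O}(E_{\tors})$, which is $M_2(\widehat\ZZ)$ or $\mathfrak O\otimes\widehat\ZZ$. The image of $\Gamma$ in $\mathfrak E^\times$ is open \cite{Ser}. Let $F$ be the fixed field of the stabiliser of $\bar P$, so that $[F:K]=n$. The image $\mathcal H$ of $\Gal(\Kbar/F)$ has index at most $Cn$. Let $k$ be the index in $\mathfrak E$ of the closed subring generated by $\mathcal H$. Comparing Haar measures at the primes dividing $k$ gives $k\prod_{\ell\mid k}(1-1/\ell)^2\le Cn$, so $k\le Cn^2$.

The group $G$ is stable under $\mathcal H$, so $k\mathfrak EG\subseteq G$. The finite $\mathfrak E$-module $k\mathfrak EG$ equals $E[\mathfrak a]$ for an ideal $\mathfrak a$ of $\mathfrak O$. Choose $\beta\in\mathfrak a$ with $0<\deg\beta\le C|E[\mathfrak a]|$. The conjugates $P+E[\mathfrak a]$ all map to $P'$, which gives the first inequality.

As $k\beta G=0$, the map $\sigma\mapsto\sigma(kP')-kP'$ is a cocycle on $\mathcal H$ with values in $E_{\tors}$. Let $k'$ be the order of its class. By Sah's lemma, $u-1$ kills this class for every scalar $u\in\mathcal H\cap\widehat\ZZ^\times$. These scalars have index at most $Cn$ in $\widehat\ZZ^\times$, so $\varphi(k')\le Cn$ and $k'\le Cn^2$. A torsion translate of $kk'P'$ lies in $E(F)$. By Theorem \ref{thm:main} its height is at least $cn^{-2}$.
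\end{proof}

\subsection{Linear groups with large orbits}
The next statement is pure group theory. It uses the classification of finite simple groups; for their automorphisms and minimal permutation degrees see \cite[Chs.~2 and 5]{KL}.

\begin{proposition}\label{prop:group}
For $0<\eta\le1/2$ there are $r_0,n_0$ with the following property. Let a finite group $\mathcal G$ act on a $\Bbbk$-vector space, and let $X$ be an orbit of size $n\ge n_0$. Suppose that every linearly independent $r$-tuple in $X$ with $r\le r_0$ has an orbit of size at least $n^{r-1/10}$. Then $\mathcal G$ has a composition factor $\mathfrak A_m$ with $m\ge n^{1-\eta}$.
\end{proposition}

\begin{proof}
A line contains at most six points of $X$. For the action of $\mathcal G$ on the lines meeting $X$, let $Y$ be a minimal block of size $b>1$, possibly the whole set. Its stabiliser $\mathcal H$ induces a primitive group $\mathcal P$ on $Y$. Two vectors on different lines of $Y$ have an orbit of size at most $6nb$. So $b\ge n^{9/10}/6$, and there are at most $6n^{1/10}$ blocks. It follows that
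\begin{equation}\label{eq:orbits}
r\le r_0\text{ independent lines of }Y\text{ have a $\mathcal P$-orbit of size at least }n^{r-1/2}.
\end{equation}

Let $u\in\mathcal P$ have prime order $\ell$, unramified in $\Bbbk$, and let $u$ move $y\in Y$. A lift of $u$ of $\ell$-power order acts non-trivially on the span of the lines $u^iy$. So this span has dimension at least $\ell-1$. A tuple of these lines has an orbit of size at most $n|u^{\mathcal P}|$, where $u^{\mathcal P}$ is the conjugacy class of $u$. Hence
\begin{equation}\label{eq:class}
|u^{\mathcal P}|\ \ge\ n^{\min\{\ell-1,\,r_0\}-2}.
\end{equation}
Let $\mathcal N=\mathcal T^k$ be a minimal normal subgroup of $\mathcal P$, with $\mathcal T$ simple.

Suppose first that $\mathcal T=\ZZ/\ell$. Then $\mathcal N$ acts regularly on $Y$. By \eqref{eq:class}, $\ell$ is bounded, so $k\ge6$ for large $n$. Let $\mathcal V\subset\mathcal N$ have rank two. A tuple in $\mathcal Vy$ has an orbit of size at most $n^3$. By \eqref{eq:orbits}, $\mathcal Vy$ spans a space of dimension at most $3$.

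The kernel of $\mathcal H\to\mathcal P$ acts on each line of $Y$ by a character. By primitivity these characters are all distinct or all equal. If they are distinct, the lines of $Y$ are independent, which is impossible as $|\mathcal Vy|\ge4$. So the kernel acts by scalars on the span of $Y$. The commutator pairing on $\mathcal N$ has an isotropic subgroup $\mathcal N_0$ of rank $3$, whose preimage acts on this span through an abelian group. Over $\mathbb C$, write a generator of $y$ as a sum of eigenvectors with distinct characters $\chi_0,\chi_1,\dots$. As $\mathcal N_0$ acts freely on $Y$, the $\chi_i/\chi_0$ generate its dual; say those with $i=1,2,3$ form a basis. Choose $u,u'\in\mathcal N_0$ on which they take the pairs of values $(\epsilon,1)$, $(1,\epsilon)$, $(\epsilon,\epsilon)$, where $\epsilon$ is a primitive $\ell$-th root of unity. Then $\langle u,u'\rangle y$ spans a space of dimension at least $4$, a contradiction.

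So $\mathcal T$ is non-abelian. By the O'Nan--Scott theorem \cite[Ch.~4]{DM}, $k\le\log_2n$. The group $\mathcal T$ has a faithful permutation representation of degree at most $n$. An element $u$ of one factor satisfies $|u^{\mathcal P}|\le k\,|u^{\operatorname{Aut}\mathcal T}|$. We exclude three cases, choosing the constants in the order in which they appear.
\begin{itemize}
\item \emph{$\mathcal T$ is classical, with natural module $\FF^d$ and $d$ large.} Then $n\ge|\FF|^{d/2}$. Let $\FF_0$ be the prime field. By Zsigmondy's theorem, $|\mathrm{PSL}_j(\FF_0)|$ has at least $j-3$ prime factors. So for a large fixed $j$ it has a prime factor $\ell\ge9j$. For $d$ large in terms of $j$, there is therefore $u\in\mathcal T$ of order $\ell$ represented by a matrix $\tilde u$ with $\operatorname{rank}(\tilde u-1)\le2j$. Automorphisms of $\mathcal T$ preserve this property, and there are at most $|\FF|^{4jd}\le n^{8j}$ such matrices. This contradicts \eqref{eq:class} if $r_0\ge9j$.
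\item \emph{$\mathcal T$ is of Lie type, of bounded rank and large order.} Then $|\operatorname{Aut}\mathcal T|\le n^C$. Take $r_0>C+3$. By Zsigmondy's theorem, the largest prime factor of $|\mathcal T|$ tends to infinity with $|\mathcal T|$. This contradicts \eqref{eq:class}.
\item \emph{$\mathcal T$ has bounded order.} Then a pair $(y,uy)$ with $uy\ne y$ has an orbit of size at most $Cn\log n$. This contradicts \eqref{eq:orbits}.
\end{itemize}
Hence $\mathcal T=\mathfrak A_m$ with $m$ large. Fix a prime $\ell\ge4/\eta$ unramified in $\Bbbk$; we may have taken $r_0\ge\ell$. Applying \eqref{eq:class} to an $\ell$-cycle gives $nm^\ell\ge n^{\ell-3}$, so $m\ge n^{1-\eta}$.

Finally let $\mathcal G_1$ be the kernel of the action of $\mathcal G$ on the blocks. There are fewer than $m$ blocks, so $\mathfrak A_m$ is not a composition factor of $\mathcal H/\mathcal G_1$. It is one of $\mathcal H$, hence of $\mathcal G_1$, hence of $\mathcal G$.
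\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ell}]
Let $0<\eta\le1/2$, and suppose that $D\hh(P)$ is less than a sufficiently small constant depending on $\eta$. Replace $P$ by the point $P'$ of Lemma \ref{lem:kummer}. This does not change the $\Gamma$-set $X$, does not increase $a(P)$, and multiplies $D\hh(P)$ by at most $C$. So we may assume
$$D\hh(P)\le1,\qquad D\le Cn^{10},\qquad n\text{ large}.$$

Let $P_1,\dots,P_r$ be conjugates of $P$ whose images in $X$ are independent over $\Bbbk$, with $r\le r_0$. Let $n'$ be the size of the $\Gamma$-orbit of $(\bar P_i)_i$. The point $(P_i)_i$ lies in no proper algebraic subgroup of $E^r$. Its degree over $K_{\tors}$ is at most $n'|G|^r\le D^r$. Theorem \ref{thm:main} for $E^r$ gives
$$\frac r{n|G|}\ \ge\ r\,\hh(P)\ \ge\ \frac{c\,D^{-r\varepsilon}}{n'^{\,1/r}|G|}.$$
For $\varepsilon$ small and $n$ large, it follows that $n'\ge n^{r-1/10}$. By Proposition \ref{prop:group}, $a(P)\ge n^{1-\eta}$. As $\eta$ is arbitrary and $n$ is large, this proves (ii).

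For (i) take $\eta=1/2$. Either $D\hh(P)\ge c$, or after the replacement above $D\le C\,a(P)^{20}$. In the second case the claim follows from \eqref{eq:mello}.
\end{proof}

\section{Abelian varieties with a supersingular prime}\label{sec:examples}

In this section we give examples to which Theorem \ref{thm:main} applies.

The hypothesis concerns one prime, so it can be imposed by a congruence.

\begin{proposition}
Let $g\ge2$, and let $p\equiv-1\pmod{4g+2}$ be prime. Let $f\in\ZZ[x]$ be monic of degree $2g+1$, with $f\equiv x^{2g+1}+1\pmod p$. Then the Jacobian of $y^2=f(x)$ has good supersingular reduction at $p$.
\end{proposition}

\begin{proof}
The reduction of $f$ is separable and $p$ is odd, so the curve has good reduction. The reduced curve is covered by the Hermitian curve $Y^{p+1}=X^{p+1}+1$. That curve is maximal over $\FF_{p^2}$, so all its Frobenius eigenvalues equal $-p$.
\end{proof}

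Ordered by height, these polynomials form a positive proportion of the monic integer polynomials of degree $2g+1$. By Hilbert's irreducibility theorem, almost all of them have Galois group $\mathfrak S_{2g+1}$. The Jacobian then has geometric endomorphism ring $\ZZ$, by Zarhin \cite{Zar}. It is therefore simple, and all its non-torsion points satisfy $\hh(P)\ge c\,D_{\tors}^{-1/g-\varepsilon}$.

\end{document}
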